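\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Quadratic Actions]{Quadratic Actions of Groups of Finite Morley Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{examples}{Examples}
\newtheorem{conjecture}{Conjecture}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Vn}{V_{\rm nil}}
\newcommand{\Vi}{V_{\rm inv}}

\begin{document}

\begin{abstract}
Let a connected group $G$ of finite Morley rank act definably, faithfully and irreducibly on an abelian group $V$. We prove that if $[V,g,g]=0$ for a single element $g\neq 1$ of $G$, then $V$ is a finite dimensional vector space over a definable algebraically closed field and $G$ acts linearly. We then classify the quadratic pairs of finite Morley rank in every characteristic other than $2$, which solves a problem of Borovik and Deloro. Nothing is assumed about the simple sections of $G$. In particular, the Cherlin--Zilber Conjecture holds for simple groups with a quadratic module. We also obtain linearity criteria for definably primitive groups of affine type.
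\end{abstract}

\maketitle

\section{Introduction}

An automorphism $g\neq 1$ of an abelian group $V$ is called \emph{quadratic} if $(g-1)^2=0$, that is, if $[V,g,g]=0$. Such elements owe their place in finite group theory to the following theorem.

\begin{fact} {\rm (Thompson)}
Let a finite group $G$ act faithfully and irreducibly on an elementary abelian $p$-group $V$, where $p\geqslant 5$. If $G$ is generated by quadratic elements, then $G$ is a central product of quasisimple groups of Lie type in characteristic $p$, and $V$ decomposes accordingly as a tensor product.
\end{fact}

\noindent
\textit{Reference.} See \cite{thompson}. The case $p=3$ has further examples. It was studied by Ho \cite{ho} and completed by Chermak \cite{chermak}, who used the classification of finite simple groups. Premet and Suprunenko \cite{ps} determined the modules for Chevalley groups, and Timmesfeld \cite{timmesfeld} extended the theory to linear groups over infinite fields. For quadratic modules of a Chevalley group which is given in advance, see also \cite{deloroQ,deloroL}.

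\medskip

In the finite Morley rank setting, the first difficulty is to find a field at all.

\begin{definition}
Let a group $G$ act on an abelian group $V$, with everything definable in a structure of finite Morley rank. The action is \emph{irreducible} if $0$ and $V$ are the only definable $G$-invariant subgroups. It is \emph{linear} if $V$ is, definably, a finite dimensional vector space over an algebraically closed field, and $G$ preserves this structure. We call $(G,V)$ a \emph{quadratic pair} if $G$ is connected, faithful, irreducible and generated by quadratic elements.
\end{definition}

Faithful irreducible actions are the actions of point stabilisers in definably primitive groups of affine type \cite{macpill,bbaffine}. Berkman and Borovik stated the basic question about them.

\begin{problem} {\rm \cite[Problem 1]{bbsharp}} \label{linproblem}
Is every faithful irreducible action of a non-trivial connected group of finite Morley rank linear?
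\end{problem}

\begin{fact} \label{known}
The answer is positive in each of the following cases.
\begin{enumerate}
\item[(a)] $V$ is torsion-free {\rm (Loveys and Wagner, \cite[Theorem A.20]{bn})}.
\item[(b)] $V$ has prime exponent $p$ and $G$ is an algebraic group over an algebraically closed field of characteristic $p$ {\rm (Borovik \cite[Theorem 4]{avb})}.
\item[(c)] $G$ is abelian {\rm (Zilber, \cite[Theorem 9.1]{bn})}, or $\rk(V)\leqslant 3$ {\rm \cite{deloro2,bingo,frecon}}.
\item[(d)] $G$ is generically $\rk(V)$-transitive on $V$ {\rm (Berkman and Borovik \cite{bbsolvable})}.
\end{enumerate}
\end{fact}

In \cite[Theorem 2]{bbsolvable}, part (b) is extended to groups with a normal simple algebraic subgroup. Thus, in odd characteristic, these results either assume that a normal subgroup of $G$ is already known, or keep the rank of $V$ under tight control. Without such restrictions one has to face simple sections of degenerate type and unidentified simple sections of odd type. Borovik and Deloro proposed quadratic action as a hypothesis under which the group and the module might be identified together.

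\begin{problem} {\rm \cite[Section 4.2]{bordel}} \label{quadproblem}
Classify the quadratic pairs of finite Morley rank.
\end{problem}

\begin{examples}
The following are quadratic:
\begin{enumerate}
\item the transvections of $\SL_m(K)$, on each $\bigwedge^jK^m$ with $0<j<m$;
\item the long root elements of a spin group, on its natural and spin modules;
\item any non-trivial automorphism of $V$ which centralises both $W$ and $V/W$ for some subgroup $W$.
\end{enumerate}
\end{examples}

Our main result says that one quadratic element is enough for a positive answer to Problem~\ref{linproblem}. There is no bound on the ranks, and no inductive hypothesis on $G$.

\begin{theorem} \label{main}
Let $G$ be a connected group of finite Morley rank acting definably, faithfully and irreducibly on an abelian group $V$. If $G$ contains a quadratic element, then the action is linear.
\end{theorem}

In characteristic $2$ every involution is quadratic, so Problem~\ref{quadproblem} concerns the other characteristics. It is solved by the case $G=Q$ of the next theorem, in which characteristic $3$ produces no exceptions.

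\begin{theorem} \label{pairs}
In Theorem~{\rm\ref{main}}, suppose that the field $K$ has characteristic different from $2$. Let $Q$ be the subgroup generated by the quadratic elements of $G$. Then
\[
G=Q\ast C_G(Q),\qquad Q=Q_1\ast\cdots\ast Q_k,\qquad V=V_0\otimes_K V_1\otimes_K\cdots\otimes_K V_k,
\]
where $Q_i$ acts on the factor $V_i$ only and is Zariski closed in $\GL(V_i)$, and $\dim V_0=1$ if $G=Q$. Each $Q_i$ is the image of a simple algebraic group over $K$ under the irreducible rational representation with one of the following fundamental highest weights $\omega_j$, in Bourbaki's numbering.
\[
\begin{array}{c|c|c|c|c|c|c|c}
\text{type} & A_l,\ C_l & B_l & D_l & E_6 & E_7 & F_4 & G_2\\ \hline
j & \text{any} & 1,\,l & 1,\,l-1,\,l & 1,\,6 & 7 & 4 & 1
\end{array}
\]
Conversely, each of these images is generated by quadratic elements.
\end{theorem}

The table is the one found by Premet and Suprunenko for algebraic groups. What is new is that no other groups or modules of finite Morley rank occur. This gives a case of the Cherlin--Zilber Conjecture.

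\begin{corollary} \label{simple}
Let an infinite simple group $G$ of finite Morley rank act definably and faithfully on an abelian group. If $G$ contains a quadratic element, then $G$ is an algebraic group over an algebraically closed field.
\end{corollary}

The next corollary is the analogue of $p$-stability for finite groups. It applies to groups without involutions, although these are not known to be solvable.

\begin{corollary} \label{stable}
Let a connected group $G$ of finite Morley rank act definably on an abelian group $V$. Suppose that no definable section of $G$ is an infinite simple algebraic group. Then every $g\in G$ with $[V,g,g]=0$ acts trivially on each definable irreducible section of $V$.
\end{corollary}

For permutation groups we obtain the following.

\begin{corollary} \label{affine}
Let $\Gamma$ be a connected definably primitive permutation group of finite Morley rank and affine type on an infinite set $\Omega$. Suppose that its regular normal subgroup $V$ has prime exponent $p$, and that one of the following holds.
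\begin{enumerate}
\item[(a)] Besides $V$, the group $\Gamma$ has another connected definable abelian $p$-subgroup of rank at least $\rk(\Omega)$.
\item[(b)] Two distinct involutions of\/ $\Gamma$ have the same non-empty set of fixed points.
\item[(c)] Some element of order $p$ has a set of fixed points of rank $\rk(\Omega)-1$.
\end{enumerate}
Then $\Omega$ is an affine space over a definable algebraically closed field, and $\Gamma$ acts by affine transformations.
\end{corollary}

We outline the proof of Theorem~\ref{main} in odd characteristic. Following Thompson, we take quadratic elements $1+x$ for which $xV$ is as small as possible, and study the subgroups generated by two of them (Section~\ref{roots}). The finite configurations which are responsible for the exceptions in characteristic $3$ are removed with the help of $2$-tori. We then show that a generic pair of conjugates generates a definably dense subgroup of some $\SL_2(K)$. As there is no Zariski topology, this needs a substitute for the principle that a generic identity holds everywhere (Lemma~\ref{generic}). Finally, we show that the field does not depend on the pair, and extend its action from $xV$ to $V$. The Jordan ring used in this last step comes from Timmesfeld's work on quadratic rank one groups; see \cite{timmesfeld} and the account in \cite{gruninger}.

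\section{Useful Facts}

We use the basic theory from \cite{abc,bn} freely, including Zilber's Indecomposability Theorem. The definable hull of a subset $S$ of a group is denoted by $d(S)$. Endomorphisms act on the left, and a set of endomorphisms is called definable if it is a uniformly definable family.

Theorem~\ref{main} and Proposition~\ref{core} may be proved in an elementary extension, so in their proofs the ambient structure is taken to be sufficiently saturated. Generic elements are always generic over a small model containing the parameters fixed so far.

\begin{fact} {\rm \cite[Lemma I.11.3]{abc}, \cite[Theorem 6.7]{bn}} \label{irred}
Let a non-trivial connected group act faithfully and irreducibly on $V$. Then $V$ has no proper non-zero invariant subgroup, definable or not. Moreover, $V$ is connected, and is either torsion-free divisible or elementary abelian.
\end{fact}

\begin{fact} {\rm \cite[Chapter 8]{bn}, \cite[Section I.4]{abc}, \cite{cr}} \label{fields}
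The following hold for rings of finite Morley rank.
\begin{enumerate}
\item[(a)] A division ring, or a commutative integral domain, is a finite or algebraically closed field.
\item[(b)] An infinite field has no proper infinite definable subring, and no non-trivial definable group of automorphisms.
\item[(c)] A commutative ring with identity is a finite product of local rings with nilpotent maximal ideals.
\end{enumerate}
\end{fact}

\begin{fact} {\rm \cite[Fact 3.3]{bbnotsharp}, \cite[Corollaries I.8.4 and I.9.11]{abc}} \label{actions}
Let $A$ be a definable group of automorphisms of a connected elementary abelian $p$-group $V$ of rank $n$.
\begin{enumerate}
\item[(a)] $A$ contains no non-trivial $p$-torus.
\item[(b)] If $A$ is a nilpotent $p$-group, then $(a_1-1)\cdots(a_n-1)=0$ for all $a_i\in A$.
\item[(c)] If $A$ is divisible abelian, then $V=C_V(A)\oplus[V,A]$.
\end{enumerate}
\end{fact}

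For a prime $\ell$, an \emph{$\ell$-unipotent} group is a definable connected nilpotent $\ell$-group of bounded exponent. The next result is due to Burdges and Cherlin.

\begin{fact} {\rm \cite[Theorem 3 and its corollary]{bc}} \label{toral}
Let $G$ be a connected group of finite Morley rank with no non-trivial $\ell$-unipotent subgroup. Then every $\ell$-element lies in an $\ell$-torus, and it lies in every maximal $\ell$-torus of $G$ which it centralises.
\end{fact}

We need two descriptions of subgroups of $\SL_2$, due to Dickson and to Poizat.

\begin{fact} {\rm \cite[Theorem 2.8.4]{gorenstein}} \label{dickson}
Let $p$ be odd and let $K=\Fp(\zeta)$ be a finite field, where $\zeta\neq 0$. The matrices
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\ \zeta&1\end{smallmatrix}\right)$
generate $\SL_2(K)$, except that for $|K|=9$ they may generate $\SL_2(5)$.
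\end{fact}

\begin{fact} {\rm \cite{poizat}} \label{poizat}
Let $K$ be an infinite field of finite Morley rank and positive characteristic. A definable Zariski dense subgroup of\/ $\SL_2(K)$ equals $\SL_2(K)$.
\end{fact}

\begin{proof}
The image of the subgroup in $\operatorname{PSL}_2(K)$ has no non-trivial abelian normal subgroup, so it contains an infinite definable simple group. By \cite[Theorem 1]{poizat}, the latter is definably isomorphic to an algebraic group over $K$. Hence it has rank at least $3\rk(K)$.
\end{proof}

In characteristic $2$ we rely on the classification of groups of even type.

\begin{fact} {\rm \cite[Proposition X.2]{abc}} \label{even}
Let $G$ be a connected group of finite Morley rank without non-trivial $2$-tori. Then $O_2(G)$ is $2$-unipotent, and $G/O_2(G)$ is a central product of a connected group without involutions and of quasisimple algebraic groups over algebraically closed fields of characteristic $2$.
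\end{fact}

\section{Linearisation Lemmas}

We begin with a standard combination of the theorems of Clifford and Schur. It reduces linearity to the construction of infinitely many endomorphisms commuting with a normal subgroup.

\begin{lemma} \label{schur}
Let a connected group $G$ act faithfully and irreducibly on $V$, and let $N\neq 1$ be a connected definable normal subgroup. Then $V$ is a direct sum of $k$ isomorphic definable irreducible $N$-modules for some $k$. The ring $\End_N(V)$ is definable and isomorphic to $M_k(D)$, where $D$ is a field centralised by $G$. If $D$ is finite, then $k=1$. If $D$ is infinite, then the action of $G$ is linear.
\end{lemma}

\begin{proof}
Since $C_V(N)=0$, a minimal non-zero definable $N$-submodule is infinite and irreducible. The group $V$ is a direct sum $U_1\oplus\cdots\oplus U_k$ of $G$-translates of it. The isotypic components are definable and finite in number, so the connected group $G$ fixes each of them. Hence there is only one, and $\End_N(V)\cong M_k(D)$ for a division ring $D$.

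Choose $0\neq v_j\in U_j$. By Zilber's theorem, every element of $V$ is a sum of a bounded number of terms $\pm gv_j$ with $g\in N$. So it is a definable condition on $w_1,\dots,w_k$ that $v_j\mapsto w_j$ extends to an $N$-endomorphism, and these extensions are uniformly definable. Thus $\End_N(V)$ is definable.

By Fact~\ref{fields}, $D$ is a field, and we identify it with the centre of $\End_N(V)$. If $D$ is finite, then $G$ centralises the finite ring $\End_N(V)$, so $k=1$. If $D$ is infinite, then it is algebraically closed and $G$ centralises it by Fact~\ref{fields}(b).
\end{proof}

For the rest of this section, $p$ is an odd prime, $V$ is a connected elementary abelian $p$-group of rank $n\geqslant 1$, and $G$ is a definable group of automorphisms of $V$. We write $E$ for the ring of all definable endomorphisms of $V$; this ring need not be definable. Note that $rV$ is connected for every $r\in E$.

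\begin{lemma} \label{ring}
For every $u\in G$, the subring of $E$ generated by $d(u)$ is definable.
\end{lemma}

\begin{proof}
Call this commutative ring $R$. The group $S=d(u)^\circ$ is divisible. Let $I$ be the ideal of $R$ generated by $S-1$. Since $R/I$ is finite, it suffices to prove that $I$ is definable.

The subgroups $Iv$, for $v\in V$, are definable and connected. Hence $[V,S]=Iv_1+\cdots+Iv_k$ for some tuple $\bar v=(v_1,\dots,v_k)$. An element of $I$ which kills $\bar v$ kills both $[V,S]$ and $C_V(S)$, so it is zero by Fact~\ref{actions}(c). Thus $r\mapsto r\bar v$ embeds $I$ in $V^k$.

The image is generated by the sets $b(S-1)\bar v$ with $b\in d(u)$. These are indecomposable and contain $0$, so the image is a sum of finitely many of them and their negatives. By injectivity, $I$ is the corresponding finite sum of sets $\pm b(S-1)$.
\end{proof}

Let $U(G)$ be the subgroup generated by all connected definable abelian $p$-subgroups of $G$. It is definable, connected and normal, and it is generated by finitely many of these subgroups. If $G$ is connected and has an element of order $p$, then $U(G)\neq 1$ by Facts~\ref{actions}(a) and~\ref{toral}.

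The following lemma replaces arguments by Zariski density.

\begin{lemma} \label{generic}
Let $f(g)$ be a finite sum of products of $g$, $g^{-1}$ and fixed elements of $E$. Let $X$ be a definable additive subgroup of $E$. If $f(g)\in X$ for generic $g\in U(G)$, then $f(g)\in X$ for all $g\in U(G)$.
\end{lemma}

\begin{proof}
Fix a finite family of connected definable abelian $p$-groups which generate $U(G)$. Choose a sequence $A_1,\dots,A_m$ from this family, with repetitions allowed, such that the type $q$ of a product $a_m\cdots a_1$ of independent generic elements $a_j\in A_j$ has maximal rank.

Let $A$ be in the family, let $g$ realise $q$, and let $a\in A$ be generic over $g$. Then $\rk(ag)\geqslant\rk(ag/a)=\rk(q)$, so $ag$ is independent of $a$ by maximality. Hence the translate $aq$ does not depend on the generic element $a$, and $A$ stabilises $q$. It follows that $q$ is the generic type of $U(G)$.

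For $c\in A$ and a map $\varphi\colon A\to E$, put $\Delta_c\varphi(a)=\varphi(ca)-\varphi(a)$. Call $\varphi$ \emph{polynomial} if, for some $s$, it is killed by every composite of $s$ such operators. The maps $a\mapsto a^{\pm1}$ are polynomial by Fact~\ref{actions}(b). Sums of polynomial maps are polynomial, and so are products, since
\[
\Delta_c(\varphi\psi)=(\Delta_c\varphi)\psi+\varphi(\Delta_c\psi)+(\Delta_c\varphi)(\Delta_c\psi).
\]
Hence $a\mapsto f(ah)$ is polynomial for each $h\in U(G)$. For large $s$ and all $c_1,\dots,c_s\in A$ we obtain
\begin{equation} \label{difference}
\sum_{I\subseteq\{1,\dots,s\}}(-1)^{|I|}f(c_Ih)=0,\qquad\text{where } c_I=\prod_{i\in I}c_i.
\end{equation}
If the $c_i$ are independent generic elements, then $c_I$ is generic for each $I\neq\varnothing$. So (\ref{difference}) shows that $f(h)\in X$ whenever $f(ah)\in X$ for $a\in A$ generic over $h$.

Now let $g\in U(G)$ be arbitrary, and take $a_j\in A_j$ independent and generic over $g$. Then $f(a_m\cdots a_1g)\in X$. Removing $a_m,\dots,a_1$ one at a time gives $f(g)\in X$.
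\end{proof}

The next proof combines Kostrikin's sandwich elements \cite{kostrikin} with Jacobson's argument for weakly closed sets \cite[Chapter II]{jacobson}.

\begin{lemma} \label{sandwich}
Let $1+x\in G$ be quadratic, and let $N$ be a normal subgroup of $G$ which leaves no proper non-zero subgroup of $V$ invariant. Then $x(gxg^{-1})x\neq 0$ for some $g\in N$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\{gxg^{-1}\mid g\in N\}$ and suppose that $yy'y=0$ for all $y,y'\in\mathcal C$. The set $\mathcal C$ is invariant under $N\langle 1+x\rangle$, so it contains $(1+y)y'(1-y)=y'+[y,y']$. Here brackets denote ring commutators. Thus the additive span $L$ of $\mathcal C$ is a Lie ring. Put
\[
\Sigma=\{s\in L\mid s^2=0,\ sLs=0\},
\]
so that $\mathcal C\subseteq\Sigma$. For $s,t\in\Sigma$ and $w\in L\cup\{1\}$ we have $s[t,w]s=0$. Hence $stwst=swtst=0$, and likewise $tswts=0$. Therefore $[s,t]w[s,t]=0$, and $\Sigma$ is closed under brackets.

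If $M\subseteq E$ is a nilpotent subring (without identity), then the groups $M^kV$ are definable and connected, so $M^n=0$. By Zorn's Lemma there is a maximal subset $\Sigma_0\subseteq\Sigma$ which generates a nilpotent ring $M$.

Suppose that $\Sigma_0\neq\Sigma$. Bracketing any element $2n$ times with elements of $\Sigma_0$ gives $0\in\Sigma_0$. So there is $s\in\Sigma\setminus\Sigma_0$ with $[\Sigma_0,s]\subseteq\Sigma_0$. Then $[M,s]\subseteq M$, and $s$ preserves every $M^kV$. As $s^2=0$, the ring generated by $M$ and $s$ is nilpotent, contrary to maximality.

Hence $\mathcal C$ generates a nilpotent ring. But then $\sum_{y\in\mathcal C}yV$ is a proper non-zero $N$-invariant subgroup of $V$.
\end{proof}

Finally, we need the analogue of Fact~\ref{fields} for Jordan division rings of endomorphisms.

\begin{lemma} \label{jordan}
Let $\Phi$ be a definable additive subgroup of $E$ which is closed under squaring, and whose non-zero elements are bijective. If $\Phi$ contains an infinite definable subfield $K$ of $E$, then $\Phi=K$.
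\end{lemma}

\begin{proof}
For $\varphi,\psi\in\Phi$ we have $\varphi\psi+\psi\varphi\in\Phi$. Since $p$ is odd, it follows that $\varphi\psi\varphi\in\Phi$, and that $\varphi\psi\in\Phi$ when $\varphi$ and $\psi$ commute. So the double centraliser in $\Phi$ of a definable commutative subset is a definable integral domain, and hence a finite or algebraically closed field.

If $K$ centralises $\Phi$, then each $\varphi\in\Phi$ lies in a definable field containing $K$, and $\varphi\in K$ by Fact~\ref{fields}(b). Otherwise, the centraliser of $\Phi$ in $K$ is a finite field $K_0$. Choose $j\in K\setminus K_0$ with $j^2\in K_0$. The map $\varphi\mapsto j\varphi j^{-1}=j^{-2}(j\varphi j)$ is an additive automorphism of $\Phi$ of order $2$. Hence $j\varphi=-\varphi j$ for some $0\neq\varphi\in\Phi$.

The double centraliser $F$ of $\varphi^2$ contains $\varphi^2$ and $j^2$, and commutes with $\varphi$ and $j$. As $F$ is finite or algebraically closed, there are $\alpha,\beta,\gamma\in F$, not all zero, such that
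\[
0=\alpha^2-\beta^2\varphi^2-\gamma^2j^2=(\alpha+\beta\varphi+\gamma j)(\alpha-\beta\varphi-\gamma j).
\]
Both factors lie in $\Phi$, so one of them is zero. Conjugating it by $j$ and then by $\varphi$ gives $\beta=\gamma=0$. Then $\alpha=0$ as well, a contradiction.
\end{proof}

\section{Pairs of Root Elements} \label{roots}

We keep the notation $p$, $V$, $n$, $E$. From now on $G$ is a \emph{connected} definable group of automorphisms of $V$ which contains a quadratic element.

Let $\delta\geqslant 1$ be the least value of $\rk(xV)$ for quadratic elements $1+x\in G$. An element $x$ attaining it is called a \emph{root element}. Given root elements $x$ and $y$, put
\[
a=1+x,\qquad b=1+y,\qquad H=d(a,b),\qquad z=xy+yx.
\]
Then $zx=xyx=xz$, and similarly $z$ commutes with $y$.

Since $z=ab+(ab)^{-1}-2$, Lemma~\ref{ring} shows that there is a smallest definable subring $Z$ of $E$ containing $1$ and $z$. It is commutative and commutes with $x$, $y$ and $H$. By Fact~\ref{fields}(c), an idempotent of $Z$ gives a decomposition
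\[
V=\Vn\oplus\Vi,
\]
where $z$ is nilpotent on $\Vn$ and is a unit of the ring $Z_1$ induced by $Z$ on $\Vi$.

On $\Vn$, the elements $x$ and $y$ generate a finite nilpotent ring. Hence $H$ induces a finite $p$-group there. We put
\[
P=C_H(\Vn),
\]
so that $H/P$ is a finite $p$-group.

On $\Vi$, the elements $e_{12}=x$, $e_{21}=z^{-1}y$, $e_{11}=z^{-1}xy$ and $e_{22}=z^{-1}yx$ are matrix units. Together with $Z_1$ they generate a copy of $M_2(Z_1)$, in which
\[
a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\]
So $H$ induces a subgroup of $\SL_2(Z_1)$, and $\rk(\Vi)=2\rk(x\Vi)=2\rk(y\Vi)\leqslant 2\delta$.

Let $K_1,\dots,K_s$ be the residue fields of $Z_1$, and let $\pi_j\colon H\to\SL_2(K_j)$ be the reduction maps. Denote the image of $z$ in $K_j$ by $\zeta_j$. If $\zeta_j$ is algebraic over $\Fp$, then $K_j=\Fp(\zeta_j)$ by the minimality of $Z$. If all the $\zeta_j$ are algebraic, then so is $z$; in this case $Z=\Fp[z]$ and $H$ are finite.

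\begin{definition}
The pair $(x,y)$ is \emph{nilpotent} if $\Vi=0$, \emph{hyperbolic} if $\rk(\Vi)=2\delta$, and \emph{mixed} otherwise.
\end{definition}

In a hyperbolic pair, $x$ and $y$ vanish on $\Vn$. Hence $V=\Vn\oplus xV\oplus yV$, the map $x\colon yV\to xV$ is bijective, and $xy$ acts on $xV$ as the automorphism $z$.

\begin{lemma} \label{nilpotent}
If $(x,y)$ is nilpotent, then $xyx=yxy=0$.
\end{lemma}

\begin{proof}
For the moment, regard $x,y$ as the generators of the graded algebra $\Fp\langle x,y\rangle/(x^2,y^2)$. Let $J$ be the ideal which they generate, and let $*$ be the anti-automorphism with $x^*=-x$ and $y^*=-y$. The group
\[
\Lambda=\{g\in 1+J\mid gg^*=g^*g=1\}
\]
contains $a$, $b$ and $1+xyx$.

If $g\in\Lambda\cap(1+J^k)$, then the term $w$ of degree $k$ in $g$ satisfies $w^*=-w$. Such terms are spanned by $(xy)^mx$ and $(yx)^my$ if $k=2m+1$, and by $h_m=(xy)^m-(yx)^m$ if $k=2m$. We have
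\[
[h_m,x]=2(xy)^mx,\qquad [y,h_m]=2(yx)^my,\qquad [(xy)^mx,y]=h_{m+1}.
\]
Since $p$ is odd, $w$ is a sum of iterated brackets of $x$ and $y$. The corresponding product of group commutators of $a$ and $b$ is congruent to $1+w$ modulo $J^{k+1}$. By induction on $k$, every element of $\Lambda$ is congruent modulo $J^k$ to an element of $\langle a,b\rangle$.

For large $k$, the ideal $J^k$ acts as zero on $V$. Therefore $1+xyx\in G$. Now $(xyx)^2=0$, and $xyxV=z(xV)$ is a proper subgroup of $xV$. The minimality of $\delta$ gives $xyx=0$. By symmetry, $yxy=0$.
\end{proof}

In the other cases, the minimality of $\delta$ is used through the following observation.

\begin{lemma} \label{unit}
Let $h\neq 1$ be a $p$-element of $P$ which commutes with $a$. Then $(x,y)$ is hyperbolic and $h=1+cx$ for a unit $c$ of $Z_1$. The same holds with $b,y$ in place of $a,x$. Moreover, for every pair $(x,y)$, the map $(\pi_1,\dots,\pi_s)$ is injective on $P$.
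\end{lemma}

\begin{proof}
On $\Vi$ we have $h=\left(\begin{smallmatrix}\alpha&c\\0&\alpha\end{smallmatrix}\right)$ with $\alpha^2=1$. Since $h$ is a $p$-element, $\alpha=1$. So $h$ is quadratic, and
\[
\rk(cx\Vi)\geqslant\delta=\rk(x\Vn)+\rk(x\Vi).
\]
Hence $x\Vn=0$ and $c$ is surjective on $x\Vi$. Then $c$ is surjective on $\Vi$, so it is not nilpotent in any local factor of $Z_1$. Thus $c$ is a unit.

Let $I$ be the nilradical of $Z_1$. The kernel of $(\pi_1,\dots,\pi_s)$ on $P$ is filtered by its intersections with the groups $1+M_2(I^k)$. If it is non-trivial, then the last non-trivial term is an $a$-invariant elementary abelian $p$-group. This contains an element $h\neq 1$ which commutes with $a$. Then $h=1+cx$ with $c$ a unit lying in $I$, which is absurd.
\end{proof}

\begin{lemma} \label{infinite}
If $Z$ is infinite, then $(x,y)$ is hyperbolic, $Z_1$ is an algebraically closed field, and $H=\SL_2(Z_1)$.
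\end{lemma}

\begin{proof}
Some $\zeta_j$ is transcendental over $\Fp$. For each such $j$, the group $\pi_j(H)$ is infinite, irreducible and generated as a definable group by unipotent elements. So it is Zariski dense, and $\pi_j(H)=\SL_2(K_j)$ by Fact~\ref{poizat}. For the other $j$, the group $\pi_j(H)$ is finite.

Let $L$ be minimal among the non-trivial connected definable normal subgroups of $H$. Then $L\leqslant P$, and each $\pi_j(L)$ is either trivial or equal to $\SL_2(K_j)$ with $K_j$ infinite. By Lemma~\ref{unit}, the centre of $L$ is a $2$-group, and we may assume that $\pi_1(L)\neq 1$. By minimality, $L\cap\ker\pi_1$ is finite, and hence central in $L$.

Choose a $p$-element $a'\in L$ with $\pi_1(a')=\pi_1(a)$. The $p$-elements $a'$ and $aa'a^{-1}$ differ by a central $2$-element of $L$, so they are equal. By Lemma~\ref{unit}, the pair is hyperbolic and $a'=1+cx$ for a unit $c$. Therefore $H=P$, and $\pi_j(L)=\SL_2(K_j)$ for every $j$.

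The group $[L,\ker\pi_1]$ is connected and finite, hence trivial. So each $\pi_j$ maps $\ker\pi_1$ into $\{\pm1\}$, and $\ker\pi_1$ is a finite central $2$-subgroup of $H$. Consequently, the upper and lower unitriangular subgroups of $\SL_2(K_1)$ lift uniquely and isomorphically to $p$-subgroups $U^+$ and $U^-$ of $H$. These contain $a$ and $b$, respectively. By Lemma~\ref{unit},
\[
U^+=1+Fx,\qquad U^-=1+F'y,
\]
where $F$ and $F'$ are definable additive subgroups of $Z_1$ which contain $1$ and map bijectively onto $K_1$.

Let $h\in H$ lift $\operatorname{diag}(\lambda,\lambda^{-1})$. Then $h$ normalises $U^\pm$, so $hxh^{-1}=\mu x$ and $hyh^{-1}=\mu'y$, where $\mu\in F$ lifts $\lambda^2$ and $\mu'\in F'$ lifts $\lambda^{-2}$. Since $h$ commutes with $Z$, we get $\mu F=F$ and $\mu\mu'z=z$, so that $\mu\mu'=1$. Every element of $K_1$ is a square. It follows that $F$ is a field and that $F'=F$.

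Finally, let $c\in F$ lift $-\zeta_1^{-1}$, and put $t=cz$. The element
\[
w=a(1+cy)a=\begin{pmatrix}1+t&2+t\\t&1+t\end{pmatrix}
\]
reduces to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ under $\pi_1$, so it conjugates $U^+$ to $U^-$. The upper left entry of $wxw^{-1}$ is $-t(1+t)$, and this must vanish. As $t$ is a unit, $t=-1$, so $z=-c^{-1}\in F$ on $\Vi$. The minimality of $Z$ gives $Z_1=F$, and then $H=\langle U^+,U^-\rangle=\SL_2(F)$.
\end{proof}

It remains to deal with mixed pairs. We first show that they could only come from $\SL_2(3)$.

\begin{lemma} \label{finite}
If $(x,y)$ is mixed, then $p=3$, and $P$ is a finite $2$-group with $\pi_j(P)\cong Q_8$ for all $j$. If no $\pi_j$ maps a given $h\in P$ to a scalar, then $h^2=-1$ on $\Vi$; and such elements $h$ exist.
\end{lemma}

\begin{proof}
By Lemma~\ref{infinite}, $Z=\Fp[z]$ and $H$ are finite. Suppose that $p$ divides $|P|$. Then $P$ meets non-trivially the centre of a Sylow $p$-subgroup of $H$ containing $a$, contrary to Lemma~\ref{unit}.

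So $P$ is a normal $p$-complement in $H$, and each $\pi_j(H)$ has a normal $p$-complement. All the groups in Fact~\ref{dickson} except $\SL_2(3)$ are perfect. Hence $p=3$, $\zeta_j=\pm1$ and $\pi_j(P)\cong Q_8$. In particular $s\leqslant 2$, and $P$ embeds in $Q_8\times Q_8$.

A group is not the union of two proper subgroups, so some $h\in P$ has no scalar image. For any such $h$, the restriction of $-h^2$ to $\Vi$ has order at most $2$. It is congruent to $1$ modulo the nilradical of $Z_1$, so it is also a $3$-element. Hence it is trivial.
\end{proof}

The connectedness of $G$ now comes into play.

\begin{proposition} \label{nomixed}
There are no mixed pairs.
\end{proposition}

\begin{proof}
Suppose otherwise, and choose a mixed pair $(x,y)$ with $\rk(\Vi)$ minimal. By Lemma~\ref{finite}, $p=3$ and $P$ contains the involution $i$ which centralises $\Vn$ and inverts $\Vi$. Let $M$ be the kernel of the action of $C_G(i)$ on $\Vn$. Then $P\leqslant M$, and $H$ normalises $M$. A quadratic element $1+r\in M$ would have $\rk(rV)\leqslant\frac12\rk(\Vi)<\delta$. Hence $M$ contains no quadratic element.

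\medskip\noindent
\textit{Step 1. If $x'=mxm^{-1}$ with $m\in M$, then either $xx'=x'x$, or $xx'+x'x=-1$ on $\Vi$.}

Put $a'=1+x'$ and $z'=xx'+x'x$. Since $x$ and $x'$ agree on $\Vn$, the map $z'$ vanishes there. By the choice of $(x,y)$, the pair $(x,x')$ is either nilpotent, or mixed with the same summands $\Vn$ and $\Vi$.

In the first case, Lemma~\ref{nilpotent} gives $aa'a^{-1}a'^{-1}=1+xx'-x'x$ and $(xx'-x'x)^2=0$. This commutator lies in $M$, so it is trivial.

In the second case, $a'a^{-1}$ centralises $\Vn$. In the matrix description of the pair $(x,x')$, it equals $\left(\begin{smallmatrix}1&-1\\z'&1-z'\end{smallmatrix}\right)$. By Lemma~\ref{finite}, its square is $-1$. The upper right entry of this square is $z'-2$, so $z'=2=-1$ on $\Vi$.

\medskip\noindent
\textit{Step 2. The first alternative holds for generic $m\in M^\circ$.}

Suppose not, and fix $k$ with $2^k>n$. Conjugating $x$ by independent generic elements of $M^\circ$, we obtain endomorphisms $x_1,\dots,x_{8k}$ of $\Vi$ with $x_j^2=0$ and $x_jx_l+x_lx_j=-1$ for $j\neq l$. The $4k$ elements $v_j=x_{2j-1}-x_{2j}$ have square $1$ and anticommute in pairs. Hence the $k$ elements
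\[
t_j=v_{4j-3}v_{4j-2}v_{4j-1}v_{4j}
\]
have square $1$ and commute in pairs. Moreover, $v_{4j}$ anticommutes with $t_j$ and commutes with $t_l$ for $l\neq j$. So the $2^k$ common eigenspaces of $t_1,\dots,t_k$ in $\Vi$ are permuted transitively, and all have the same rank. This gives $\rk(\Vi)\geqslant 2^k>n$, a contradiction.

\medskip\noindent
\textit{Step 3. There is a normal $3$-subgroup $O$ of $M^\circ$ with $[H,M^\circ]\leqslant O$.}

By the descending chain condition, the centraliser of the class $a^{M^\circ}$ is the centraliser of finitely many of its elements. By Step 2, a generic conjugate of $a$ commutes with these, and hence with the whole class. So $a^{M^\circ}$ generates an elementary abelian $3$-group, and $[a,M^\circ]$ is a normal $3$-subgroup of $M^\circ$. The same holds for $b$. Take $O=[a,M^\circ][b,M^\circ]$.

\medskip\noindent
\textit{Step 4. The contradiction.}

An elementary abelian $2$-subgroup of $G$ has at most $n$ non-zero eigenspaces on $V$, so it is finite. Thus Fact~\ref{toral} applies to $G$ with $\ell=2$.

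Let $T$ be the connected component of a Sylow $2$-subgroup of $C_G(i)$ containing $P$. Then $T$ is a maximal $2$-torus of $C_G(i)$, normalised by $P$. Since $i$ lies in a maximal $2$-torus of $G$, the conjugacy of Sylow $2$-subgroups of $C_G(i)$ shows that $T$ is a maximal $2$-torus of $G$.

The group $[T,P]$ is divisible and lies in $M$, hence in $M^\circ$. By Step 3, $[T,P,P]\leqslant T\cap O=1$. Therefore $[t,h]^{|P|}=[t,h^{|P|}]=1$ for $t\in T$ and $h\in P$. So the divisible group $[T,P]$ is trivial. Now Fact~\ref{toral} gives $P\leqslant T$, whereas $P$ is not abelian.
\end{proof}

\section{Proof of Theorem \ref{main}}

We continue with the assumptions of Section~\ref{roots}. The following proposition constructs the field.

\begin{proposition} \label{core}
Suppose that $N=U(G)$ acts irreducibly on $V$. Then $D=\End_N(V)$ is an algebraically closed field, and $1+Dx\leqslant G$ for every root element $x$.
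\end{proposition}

\begin{proof}
Fix a root element $x$, and put $W=xV$ and
\[
X=\{r\in E\mid 1+r\in G,\ rV\leqslant W,\ r(\ker x)=0\}.
\]
Since $W\leqslant\ker x$, the product of any two elements of $X$ is zero. So $X$ is a definable additive group. By the minimality of $\delta$, every non-zero $r\in X$ is a root element with $rV=W$. For $g\in N$ we write $x_g=gxg^{-1}$.

\medskip\noindent
\textit{Step 1. Let $0\neq r\in X$. For $g\in N$ generic over $r$, the pair $(r,x_g)$ is either nilpotent or as in Lemma~{\rm\ref{infinite}}. For all $g\in N$, we have $rx_gr\in X$.}

If the first assertion fails, then by Proposition~\ref{nomixed} the pair is hyperbolic and its ring $Z$ is finite. So $(rx_g)^mr=r$ for some $m\geqslant 1$. By Lemma~\ref{generic}, this identity holds for all $g\in N$. At $g=1$ it gives $r=0$, since $rx=0$. This is a contradiction.

Hence, for generic $g$, either $rx_gr=0$, or $1+rx_gr=1+zr$ lies in the group $\SL_2(Z_1)$ of the pair. In both cases $rx_gr\in X$. Lemma~\ref{generic} extends this to all $g\in N$.

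\medskip

By Lemma~\ref{sandwich}, $xx_gx$ does not vanish identically on $N$. By Lemma~\ref{generic}, it does not vanish for generic $g$. So for generic $g\in N$, the pair $(x,x_g)$ is as in Lemma~\ref{infinite}. We denote its field $Z_1$ by $F_g$. The group $\SL_2(F_g)$ is generated by $1+F_gx$ and $1+F_gx_g$, so it lies in $N$.

\medskip\noindent
\textit{Step 2. For generic $g$, we have $X=F_gx$ and $gXg^{-1}=F_gx_g$.}

Put $y=z^{-1}x_g$, where $z=xx_g+x_gx$ is inverted in $F_g$. Then $y$ is conjugate to $x_g$ in $\SL_2(F_g)$, and hence to $x$ under $N$. Also, $xy$ is the identity on $W$, and $V=\ker x\oplus yW$. So $r\mapsto ry|_W$ is an additive isomorphism from $X$ onto a definable group $\Phi$ of endomorphisms of $W$.

If $0\neq r\in X$, then $ryW=rV=W$. Hence $(r,y)$ is not nilpotent. It is therefore hyperbolic, and $ry$ is bijective on $W$. By Step 1, $ryr\in X$, and $(ry)^2=(ryr)y$ shows that $\Phi$ is closed under squaring. Finally, $\Phi$ contains the field $F_g|_W$, which is the image of $F_gx$.

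Lemma~\ref{jordan}, applied to $W$, gives $\Phi=F_g|_W$. That is, $X=F_gx$. The second equality follows by applying the first to $g^{-1}$ and conjugating by $g$, since the pairs $(x_g,x)$ and $(x,x_g)$ have the same field.

\medskip

In particular, the field
\[
K=\{k\in\End(W)\mid kx\in X\}=F_g|_W
\]
does not depend on $g$.

\medskip\noindent
\textit{Step 3. There is a definable automorphism $\theta$ of $K$ such that, for generic $g\in N$,}
\begin{equation} \label{semilinear}
xg(kw)=\theta(k)\,xgw\qquad\text{for all }k\in K,\ w\in W.
\end{equation}

Since $gW=x_gV$, the map $xg$ restricts to a bijection of $W$. Given $k\in K$, Step 2 provides $c\in F_g$ with $g(kx)g^{-1}=cx_g$. For $w=xv$ we get
\[
xg(kw)=xcx_ggv=c\,xgw.
\]
So conjugation by $xg|_W$ maps $K$ into itself. By Fact~\ref{fields}(b), it induces an automorphism $\theta_g$ of $K$, uniformly definable from $g$.

The algebraic closure of $\Fp$ in $K$ lies in the base model and is preserved by $\theta_g$. The restriction of $\theta_g$ to it is therefore determined by the type of $g$. As $N$ has a unique generic type, any two of the maps $\theta_g$ agree on an infinite definable subfield. By Fact~\ref{fields}(b), they are equal.

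\medskip\noindent
\textit{Step 4. Every $k\in K$ extends to an $N$-endomorphism of $V$.}

We claim that for each $v\in V$ there is a unique $v'\in V$ such that
\begin{equation} \label{scalar}
xgv'=\theta(k)\,xgv\qquad\text{for }g\in N\text{ generic over }k,v,v'.
\end{equation}

The elements $u\in V$ with $xgu=0$ for $g$ generic over $u$ form an $N$-invariant subgroup. It meets $W$ trivially, so it is zero. This proves uniqueness.

For existence, first let $v=hw$ with $h\in N$ and $w\in W$. If $g$ is generic over $h$, then $gh$ is generic, so (\ref{semilinear}) shows that $v'=h(kw)$ satisfies (\ref{scalar}). Condition (\ref{scalar}) is additive in $(v,v')$, and $V=\sum_{h\in N}hW$ by irreducibility. This proves the claim.

The map $v\mapsto v'$ is additive and agrees with $k$ on $W$. Replacing $g$ by $gh$ in (\ref{scalar}) shows that it commutes with every $h\in N$.

\medskip

Thus $D$ is infinite. By Lemma~\ref{schur}, it is a definable algebraically closed field. The elements of $D$ which preserve $W$ and induce an element of $K$ on it form an infinite definable subring, which must be $D$. Hence $Dx\subseteq X$.
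\end{proof}

We can now treat all characteristics.

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
By Facts~\ref{irred} and~\ref{known}(a), we may assume that $V$ is a connected elementary abelian $p$-group.

Let $p$ be odd. A quadratic element has order $p$, so $N=U(G)\neq 1$. If the action is not linear, then Lemma~\ref{schur} shows that $N$ is irreducible and $\End_N(V)$ is finite. This contradicts Proposition~\ref{core}.

Let $p=2$. Then $G$ contains an involution, but no non-trivial $2$-torus. By Facts~\ref{even} and~\ref{actions}(b) and irreducibility, $O_2(G)=1$. So $G$ has a definable normal subgroup $N$ which is a quasisimple algebraic group in characteristic $2$. By Lemma~\ref{schur}, $N$ acts faithfully on an irreducible summand of $V$. By Fact~\ref{known}(b), this summand has infinitely many $N$-endomorphisms. Now Lemma~\ref{schur} shows that the action of $G$ is linear.
\end{proof}

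\section{Quadratic Pairs}

Once the field is available, the standard theory of algebraic groups \cite{jantzen} can be used.

\begin{proof}[Proof of Theorem~{\rm\ref{pairs}}]
The Zariski closure $\overline G$ of $G$ in $\GL(V)$ is connected and irreducible. So it is a central product of a group of scalars and of simple algebraic groups, and $V$ is a tensor product of irreducible modules for the simple factors.

In characteristic different from $2$, the tensor product of two unipotent Jordan blocks of size $2$ is not quadratic. Hence a quadratic element acts non-trivially on only one tensor factor, and lies in one simple factor of $\overline G$. Let $Q_1,\dots,Q_k$ be the simple factors which contain a quadratic element of $G$. Let $V_1,\dots,V_k$ be their modules, and let $V_0$ be the tensor product of the remaining ones.

We show that $Q_i\leqslant G$. Take a quadratic element $a\in G\cap Q_i$. Let $S$ be the group of elements of $Q_i$ which act on $Q_i$, by conjugation, like some element of $G$. It is definable and Zariski dense in $Q_i$. Since $G$ is connected, $S=S^\circ Z(Q_i)$. We claim that
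\begin{equation} \label{line}
1+Kx\leqslant S^\circ\quad\text{for some }x\in\End_K(V_i)\text{ with }x\neq0,\ x^2=0.
\end{equation}

In characteristic $0$, take $x=a-1$. The non-zero definable additive group $\{t\in K\mid 1+tx\in G\}$ is invariant under multiplication by $\mathbb Z$. By Fact~\ref{fields}(b), it is invariant under $K$, and (\ref{line}) follows.

In characteristic $p$, the order of $Z(Q_i)$ is prime to $p$, so $a\in S^\circ$. Hence $N=U(S^\circ)$ is non-trivial. Being connected and normal in $S^\circ$, it is Zariski dense in $Q_i$. So the only $K$-linear $N$-endomorphisms of $V_i$ are scalars. Apply Lemma~\ref{schur} to the action of $S^\circ K^*$ on $V_i$. The ring $\End_N(V_i)$ contains $K$, so its centre $D$ is infinite. As $D$ commutes with $K$, it consists of scalars, and thus $D=K$. Then all of $\End_N(V_i)$ is $K$-linear, so this ring equals $K$ and $N$ is irreducible on $V_i$. Now (\ref{line}) follows from Proposition~\ref{core}, applied to $S^\circ$.

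The $S$-conjugates of the closed connected group $1+Kx$ generate a closed subgroup, which is normal in $Q_i$ by density. So $S=Q_i$. Then $G\cap Q_i$ is a non-central normal subgroup of $Q_i$, and $Q_i\leqslant G$. It follows that $Q=Q_1\ast\cdots\ast Q_k$ and $G=Q\ast C_G(Q)$.

It remains to find the highest weights. In odd characteristic they are given by \cite{ps}; we include a short argument which also covers characteristic $0$. Write $Q_i=\rho(\widetilde Q)$, where $\widetilde Q$ is simply connected and $\rho$ is irreducible with highest weight $\lambda$.

The elements $x$ with $x^2=0$ and $1+Kx\leqslant Q_i$ form a closed cone, which is non-zero by (\ref{line}). By Borel's Fixed Point Theorem, we may choose $x\neq0$ so that $1+Kx$ is normal in a Borel subgroup. Then $1+Kx$ is the root subgroup of the highest root $\alpha$. The only other possibility is the highest short root in type $G_2$ with $p=3$, and we avoid it by composing $\rho$ with the exceptional isogeny.

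In characteristic $p$, the remark on Jordan blocks shows that Steinberg's tensor product decomposition of $\rho$ has only one factor. Removing a Frobenius twist does not change the image, so we may assume that $\lambda$ is restricted. Thus $d\rho\neq0$ in every characteristic.

After rescaling $x$, we have $\rho(u_\alpha(t))=1+t^qx$, where $q$ is $1$ or a power of the characteristic. A root vector for $\alpha$ generates the Lie algebra of $\widetilde Q$ as a $\widetilde Q$-module, so $d\rho$ does not kill it. Hence $q=1$. Under the root $\SL_2$-subgroup for $\alpha$, a highest weight vector therefore generates a module whose weights are among $\lambda$ and $\lambda-\alpha$. Since $\lambda$ is dominant and non-zero, this gives
\[
\langle\lambda,\alpha^\vee\rangle=1.
\]
The dominant solutions of this equation are exactly the weights in the table.

Conversely, for such $\lambda$ the weights of $\alpha^\vee$ on the module lie in $\{-1,0,1\}$. So the long root elements are quadratic, and they generate the group.
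\end{proof}

\begin{proof}[Proof of Corollaries~{\rm\ref{simple}} and~{\rm\ref{stable}}]
A connected, faithful and irreducible group with a quadratic element has a definable normal subgroup which is an infinite quasisimple algebraic group. This follows from Theorem~\ref{pairs} or, in characteristic $2$, from the proof of Theorem~\ref{main}. Applied to the group induced by $G$ on an irreducible section, it gives Corollary~\ref{stable}.

Now let $G$ be as in Corollary~\ref{simple}. Take a definable $G$-invariant series of the module whose factors are either finite, or connected with no proper infinite definable invariant subgroup. Since $G$ is connected and not nilpotent, it acts non-trivially on some infinite factor $U$. Then $U/C_U(G)$ is irreducible, and $G$ acts on it faithfully by simplicity. The given element is still quadratic there, so the first paragraph shows that $G$ is algebraic.
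\end{proof}

\section{Primitive Groups of Affine Type}

Let $\Gamma$ and $\Omega$ be as in Corollary~\ref{affine}, and put $n=\rk(\Omega)$. By \cite{macpill}, the choice of a point identifies $\Omega$ with $V$ and $\Gamma$ with $V\rtimes G$. The point stabiliser $G$ is connected, faithful and irreducible on $V$. By Theorem~\ref{main}, it is enough to find a quadratic element in $G$. In case (a), this is done by Thompson's replacement argument \cite[Chapter 8]{gorenstein}, with ranks in place of orders.

\begin{lemma} \label{replacement}
Let $A\neq 1$ be a connected definable abelian $p$-subgroup of $G$ with $\rk(A)+\rk(C_V(A))\geqslant n$. Then $A$ contains a quadratic element.
\end{lemma}

\begin{proof}
Among the non-trivial connected definable subgroups of $A$, consider those maximising $\mu(B)=\rk(B)+\rk(C_V(B))$. Replace $A$ by a minimal one. Suppose that $A$ acts non-trivially on $M=[v,A]$ for some $v\in V$, and put $B=C_A(M)<A$.

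Let $a,a'\in A$ satisfy $av-a'v\in C_V(A)$, and put $c=aa'^{-1}$. Then $(c-1)v\in C_V(A)$. Since $A$ is abelian, $c$ centralises $M$. So the fibres of the map $a\mapsto(a-1)v+C_M(A)$ lie in cosets of $B$. Hence $\rk(A/B)\leqslant\rk(M/C_M(A))$, that is,
\[
\rk(B)+\rk(M+C_V(A))\geqslant\mu(A)\geqslant n.
\]
As $B$ centralises $M+C_V(A)$, the choice of $A$ forces $B$ to be finite. Then $V=M+C_V(A)$, so $[V,A]=[V,A,A]$. By Fact~\ref{actions}(b), $[V,A]=0$, which is impossible. Therefore $[V,A,A]=0$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{affine}}]
(a) Let $B\neq V$ be such a subgroup, and let $A$ be its projection to $G$. Then $A\neq 1$ and $B\cap V\leqslant C_V(A)$, so Lemma~\ref{replacement} applies.

(b) We may assume that the two involutions $i$ and $j$ lie in $G$. If $p=2$, they are quadratic. If $p$ is odd, they both centralise $W=C_V(i)=C_V(j)$ and invert $V/W$. Hence $ij$ is quadratic.

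(c) We may assume that the element $g$ lies in $G$. Then $[V,g]$ is connected of rank $1$, and $g-1$ is nilpotent on it. So $[V,g,g]=0$.
\end{proof}

We have not settled Problem~\ref{linproblem} for groups without quadratic elements. Our method depends on the fact that two square-zero endomorphisms generate a ring which is a finitely generated module over its centre, and this fails in higher degree. For the groups which matter most in the study of generic transitivity, we expect that this case does not arise.

\begin{conjecture}
A connected group of finite Morley rank which acts definably, faithfully, irreducibly and generically $2$-transitively on an infinite abelian group contains a quadratic element.
\end{conjecture}

By Theorem~\ref{main}, this would make every connected, definably primitive, generically $3$-transitive group of affine type a group of affine transformations over an algebraically closed field, whatever the rank of the underlying set.

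\end{document}
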